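# Bernstein inequalities in Clifford algebras and thermalization of interacting fermions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider $n$ fermionic modes with Hamiltonian $H_0+V$, where $H_0$ is an arbitrary quadratic operator and $V$ is an even few-body interaction of local strength $J$. Suppose that $\beta J$ is below a constant depending only on the degree of $V$. We prove that the Davies generator and a KMS-symmetric Gibbs sampler with single-fermion couplings then have spectral gap at least $1/2$, and that the purified Gibbs state is reached from any initial state in $O(\log n)$ cooling steps. Nothing is assumed about the size, range or geometry of the hopping. For the Hubbard model on any graph, this gives fast mixing for interactions up to a universal constant times the temperature.

# Table of contents

1. Introduction
2. Bernstein inequalities in Clifford algebras
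3. Almost canonical annihilators
4. Gibbs states
5. Applications

Appendix A. The Dirichlet form

# 1 Introduction

We study how fast interacting fermions relax to the Gibbs state $\rho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$. Weak coupling to a heat bath is described by the generator of Davies [Dav74]. Chen–Kastoryano–Gilyén [CKG23] and Ding–Li–Lin [DLL24] constructed related generators which satisfy detailed balance exactly and can be simulated on a quantum computer. In both cases the basic problem is to bound the spectral gap uniformly in the size of the system.

Tong–Zhan [TZ25] and Šmíd–Meister–Berta–Bondesan [SMBB25a] obtained such a bound for lattice fermions at any temperature. They require the interaction to be below a threshold which depends on $\beta$, on the dimension and on the hopping. Logarithmic mixing times were later proved for perturbations of quadratic Hamiltonians without hopping [SMBB25b]. Rouzé–Stilck França [RF26] proved them in the presence of hopping, in a range of interactions which shrinks exponentially with $\beta$.

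On the classical side, the free energy can be computed efficiently in a range which shrinks polynomially [CRC+25], see the comparison in [RF26]. For sufficiently weak interactions the Gibbs state is also a mixture of Gaussian states [HZL26]. All these works use the geometry of the lattice. Fast mixing without geometry has been proved at high temperature, for all-to-all systems [Ber26] and for the SYK model [CZZ26].

This leaves open how strong the interaction may be at a given temperature. Bakshi–Moitra–Tan [BMT26] ask more generally which energy scales of the Hubbard model govern efficient Gibbs sampling. They show that a temperature above a multiple of the hopping suffices, whatever the repulsion $U$. We settle the complementary regime: a temperature above a multiple of $|U|$ suffices, whatever the hopping.

The obstacle is that a fermion crosses many sites during the thermal time $\beta$. The proofs in [TZ25, SMBB25a] combine Lieb–Robinson bounds with the stability theorem of Hastings [Has19], and they pay for the volume of the region explored. We measure an observable by its degree as a polynomial in the fields, which the free evolution does not change. The commutator with the interaction is controlled linearly in the degree, by an inequality of Kuwahara [Kuw16]. What has to be supplied is a stability theory which uses only the degree.

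Our results are the following. Throughout, $J$ is the local strength of the interaction (Definition 2.3) and $c_q>0$ depends only on its degree $q$.

a) We introduce a seminorm on Hamiltonians, the best constant in a Bernstein inequality. Under the interacting evolution it grows at a rate $O(J)$, independently of $H_0$ (Section 2.3).

b) We prove a stability theorem without geometry. If operators with a common null vector are close to canonical annihilators in this seminorm, then their sum of squares is gapped, and the null vector can be prepared in logarithmically many steps (Theorem 3.2).

c) For $\beta J\leqslant c_q$ and every quadratic $H_0$, the Gibbs state satisfies a dimension-free Poincaré inequality (Theorem 4.4). The Davies generator and a sampler of the form considered in [DLL24] have gap at least $1/2$ (Theorem 5.1).

d) In the same range, the purified Gibbs state can be prepared with total Hamiltonian evolution time $\beta n$, up to logarithms (Theorem 5.3).

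e) These results apply to the Hubbard model on any graph for $\beta|U|\leqslant 4c_4$. In the class of interactions we consider, the gap bound is false for $\beta J\geqslant2$, so the threshold has the optimal order (Section 5.3).

The logarithmic convergence in b) concerns a cooling channel on two copies of the system. For the Lindbladians on a single copy we prove a gap, which only gives a mixing time $O(n+\beta\|H\|)$. We have not tried to make $c_q$ numerically useful, and we do not claim that the threshold is optimal for a particular band structure.

# 2 Bernstein inequalities in Clifford algebras

This section contains the estimates which replace Lieb–Robinson bounds. None of the constants depends on the number of generators.

## 2.1 Polynomials and seminorms

Let $N$ be even and let $\mathcal A$ be the matrix algebra generated by self-adjoint $\gamma_1,\dots,\gamma_N$ with $\{\gamma_i,\gamma_j\}=2\delta_{ij}$. The operator norm is denoted by $\|\cdot\|$. For $S\subset\{1,\dots,N\}$, let $\gamma_S$ be the ordered product of the $\gamma_i$, $i\in S$, times a phase which makes it self-adjoint. For real $m\geqslant0$ set
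$$\mathcal A_m:=\operatorname{span}\{\gamma_S:|S|\leqslant m\}.$$
This filtration depends only on the linear span of the generators, and $\mathcal A_m\mathcal A_k\subset\mathcal A_{m+k}$. A *quadratic Hamiltonian* is a real combination of the $\gamma_S$ with $|S|\in\{0,2\}$. Its Heisenberg evolution preserves every $\mathcal A_m$.

**Definition 2.1.** *The Bernstein seminorm of $R\in\mathcal A$ is*
$$b(R):=\sup_{m\geqslant1}\ \sup_{0\neq A\in\mathcal A_m}\frac{\|[R,A]\|}{m\|A\|}.$$
*For a seminorm $p$ on $\mathcal A$ and $r\geqslant1$, define*
$$p_r(A):=\inf\Big\{\sum_{k\geqslant0}k^r\,p(A_k)\ :\ A=\sum_{k\geqslant0}A_k,\ A_k\in\mathcal A_k\Big\},$$
*where the sums are finite. When $p$ is the operator norm we write $\ell:=p_1$.*

**Remark 2.2.** The $p_r$ are seminorms which vanish on scalars, and $b(R^*)=b(R)$. The definitions give
$$\|[R,A]\|\leqslant b(R)\,\ell(A),\qquad \operatorname{dist}(A,\mathbb C)\leqslant\ell(A)\leqslant N\|A\|.\tag{2.1}$$
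For a $^*$-automorphism $\alpha$ we have $\|[\alpha R,A]\|=\|[R,\alpha^{-1}A]\|$. Hence
$$\ell\circ\alpha^{-1}\leqslant M\ell\quad\Longrightarrow\quad b\circ\alpha\leqslant Mb.\tag{2.2}$$
In particular, $b$ is invariant under quadratic evolutions.

## 2.2 Interactions

**Definition 2.3.** *A $(q,J)$-interaction is an operator $V=\sum_Sv_S\gamma_S$ with real coefficients, where $S$ runs over non-empty sets of even cardinality at most $q$, such that*
$$\max_i\sum_{S\ni i}|v_S|\leqslant J.$$

We use the classical inequality of Bernstein [Boa54, Chapter 11]: if $F(t)=\sum_jc_je^{\mathrm i\omega_jt}$ is a finite sum with real frequencies $|\omega_j|\leqslant\sigma$, then $|F'(0)|\leqslant\sigma\sup_{t\in\mathbb R}|F(t)|$. By the Hahn–Banach theorem it also holds for vector-valued $F$, with any seminorm in place of the modulus.

**Lemma 2.4.** *Let $V$ be a $(q,J)$-interaction and let $A\in\mathcal A_m$. Then*
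$$\|[V,A]\|\leqslant2qJm\,\|A\|,\qquad b([V,A])\leqslant2q^2Jm\,b(A).\tag{2.3}$$

**Proof.** Give each $S$ with $v_S\neq0$ an independent exponential clock of rate $|v_S|$. Select $S$ if its clock rings before those of all the other sets which meet $S$. This has probability $|v_S|/w_S$, where
$$w_S:=\sum_{S'\cap S\neq\emptyset}|v_{S'}|\leqslant qJ.$$
The selected sets are disjoint, and $V$ is the expectation of $W:=\sum_{S\text{ selected}}\operatorname{sgn}(v_S)\,w_S\gamma_S$. By convexity it suffices to prove (2.3) with $W$ in place of $V$.

The terms of $W$ commute. Let $\alpha_t:=e^{\mathrm itW}\cdot e^{-\mathrm itW}$. For $|T|\leqslant m$ we have
$$\alpha_t(\gamma_T)=\prod_S\big(\cos(2tw_S)+\mathrm i\operatorname{sgn}(v_S)\sin(2tw_S)\,\gamma_S\big)\,\gamma_T,$$
where the product is over the selected $S$ for which $\gamma_S$ anticommutes with $\gamma_T$. Each such $S$ meets $T$, so there are at most $m$ factors. It follows that $t\mapsto\alpha_t(A)$ has frequencies in $[-2qJm,2qJm]$, and that $\alpha_t\mathcal A_m\subset\mathcal A_{qm}$ for all $m$ and $t$.

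By (2.2), $b(\alpha_tA)\leqslant q\,b(A)$, while $\|\alpha_tA\|=\|A\|$. Bernstein's inequality for the seminorms $\|\cdot\|$ and $b$ gives the two claims. □

**Remark 2.5.** For spin systems, the first inequality in (2.3) and the reduction to commuting Hamiltonians are due to Kuwahara [Kuw16]. The second inequality is what allows us to treat nested commutators as generators in their own right.

## 2.3 Real-time evolution

Let $H=H_0+V$, with $H_0$ quadratic and $V$ a $(q,J)$-interaction. Write $\tau_t:=e^{\mathrm itH}\cdot e^{-\mathrm itH}$, and let $\tau^0_t$ be the evolution generated by $H_0$.

**Proposition 2.6.** *There is $C=C(q,r)$ such that, for all $R\in\mathcal A$ and $t\in\mathbb R$,*
$$b_r(\tau_tR)\leqslant Ce^{CJ|t|}\,b_r(R).$$

**Proof.** We may assume $J>0$. Put $\kappa:=2q^2J$ and $t_0:=(2e(q+1)\kappa)^{-1}$. Let $p$ be either $\|\cdot\|$ or $b$. We first show that, for $|t|\leqslant t_0$,
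$$p\circ\tau_t\leqslant Mp\quad\Longrightarrow\quad p_r\circ\tau_t\leqslant C(q,r,M)\,p_r.\tag{2.4}$$

Let $A\in\mathcal A_m$ with $m\geqslant1$ an integer, and consider the Dyson series $\tau_tA=\sum_{j\geqslant0}A^{(j)}$. Here $A^{(j)}$ is an integral, over a simplex of volume $|t|^j/j!$, of $j$ commutators with $V$ separated by free evolutions. The free evolutions preserve both $p$ and the degree. Hence $A^{(j)}\in\mathcal A_{m+jq}$, and Lemma 2.4 gives, for $j\geqslant m$,
$$p(A^{(j)})\leqslant\frac{(\kappa|t|)^j(m+jq)^j}{j!}\,p(A)\leqslant2^{-j}p(A).$$

We do not estimate the first $m$ terms separately. Their sum belongs to $\mathcal A_{(q+1)m}$ and equals $\tau_tA-\sum_{j\geqslant m}A^{(j)}$, so its seminorm is at most $(M+1)p(A)$. Therefore
$$p_r(\tau_tA)\leqslant(q+1)^r\Big((M+1)m^r+\sum_{j\geqslant1}j^r2^{-j}\Big)p(A)\leqslant C(q,r,M)\,m^rp(A).$$
Applying this to each term of a decomposition proves (2.4).

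Take first $p=\|\cdot\|$ and $M=r=1$. This gives $\ell\circ\tau_t\leqslant M_q\ell$ for $|t|\leqslant t_0$, and hence $b\circ\tau_t\leqslant M_qb$ by (2.2). We can then apply (2.4) with $p=b$. The claim follows by iterating over time intervals of length $t_0$. □

**Corollary 2.7.** *There is $C=C(q,r)$ such that, for all $Q\in\mathcal A_2$ and $t\in\mathbb R$,*
$$b_r(\tau_tQ-\tau_t^0Q)\leqslant CJ|t|\,e^{CJ|t|}\,b(Q).$$

**Proof.** We have $\tau_tQ-\tau^0_tQ=\mathrm i\int_0^t\tau_s([V,\tau^0_{t-s}Q])\,\mathrm ds$. The commutator belongs to $\mathcal A_{q+2}$, and its Bernstein seminorm is at most $4q^2J\,b(Q)$ by Lemma 2.4. Now apply Proposition 2.6. □

# 3 Almost canonical annihilators

The vacuum of a family of canonical annihilators can be prepared in one step, by exchanging the system with an empty bath. We show that the same operation is still a strict contraction when the annihilators are perturbed. Preparing a common null vector by dissipation is a familiar idea [KBD+08, VWC09], as is proving convergence by contracting a seminorm on observables [MZ95]. Here the seminorm is $\ell$, and the perturbation need not be local.

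## 3.1 The cooling channel

Let $\mathcal H$ be the Fock space of canonical annihilators $a_1,\dots,a_\nu$, with parity operator $\Pi$. Let $\mathcal F$ be a second Fock space, with annihilators $d_1^0,\dots,d^0_\nu$ and vacuum $\Omega$. On $\mathcal H\otimes\mathcal F$ put $d_j:=\Pi\otimes d_j^0$.

We apply Section 2 to $\mathcal A=B(\mathcal H\otimes\mathcal F)$, which has $2\nu$ *system* generators coming from the $a_j$ and $2\nu$ *bath* generators coming from the $d_j$. The system generators generate $\mathcal S:=B(\mathcal H)$. The seminorm $\ell$ of an element of $\mathcal S$ is always computed within $\mathcal S$.

**Definition 3.1.** *Given $L_1,\dots,L_\nu\in\mathcal S$, set*
$$G:=\frac\pi2\sum_j(L_j^*d_j+d_j^*L_j),\qquad G_0:=\frac\pi2\sum_j(a_j^*d_j+d_j^*a_j).$$
*Let $E:\mathcal A\to\mathcal S$ be the compression to $\mathcal H\otimes\Omega$. The cooling channel, in the Heisenberg picture, is*
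$$\Phi(A):=E(e^{\mathrm iG}Ae^{-\mathrm iG}),\qquad A\in\mathcal S.$$

**Theorem 3.2.** *There is a universal $\varepsilon_0>0$ with the following property. Suppose that $L_j\Psi=0$ for all $j$ and some unit vector $\Psi\in\mathcal H$, and that $b_6(G-G_0)\leqslant\varepsilon_0$. Then:*

*i. For all $A\in\mathcal S$ and $k\geqslant0$,*
$$\|\Phi^k(A)-\langle\Psi,A\Psi\rangle\|\leqslant4\nu\,4^{-k}\|A\|.$$

*ii. For all $X\in\mathcal H$,*
$$\sum_j\|L_jX\|^2\geqslant\tfrac12\big(\|X\|^2-|\langle\Psi,X\rangle|^2\big).$$

## 3.2 Generators of unbounded degree

The perturbation $G-G_0$ has components of every degree, and we only know that they decay polynomially. Estimating its Dyson series term by term gives no bound uniform in $\nu$. The next lemma truncates the series at a different order on each dyadic scale.

Let $\mathcal A^{(\mu)}$ be the span of the monomials which contain at most $\mu$ system generators and any number of bath generators.

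**Lemma 3.3.** *Let $0<\varepsilon\leqslant1$. For $t\in[0,1]$ let $R(t)=\sum_{l=1}^IR_l(t)$, where the $R_l$ are continuous, self-adjoint, and satisfy*
$$R_l(t)\in\mathcal A_{2^l},\qquad b(R_l(t))\leqslant\varepsilon\,64^{-l}.$$
*Let $\dot X=\mathrm i[R(t),X]$, with $X(0)\in\mathcal A_m\cap\mathcal A^{(0)}$, $m\geqslant1$ and $\|X(0)\|\leqslant1$. Then, with a universal constant $C$,*
$$\operatorname{dist}(X(1),\mathcal A^{(\mu)})\leqslant C\varepsilon m\,\mu^{-2}\qquad\text{for all }\mu\geqslant\max(1,\varepsilon m).$$

**Proof.** Put $\delta_l:=\mathrm i[R_l(t),\cdot\,]$ and $D_l:=\lfloor\mu4^{-l}\rfloor$. For multi-indices $j$ in the box $\prod_l\{0,\dots,D_l\}$, define the Dyson coefficients by $X_0(t):=X(0)$ and
$$\dot X_j=\sum_l\delta_lX_{j-e_l},\qquad X_j(0)=0\qquad(j\neq0).$$
Here $e_l$ is the $l$-th unit vector, and terms with a negative index vanish. All sums over multi-indices below are restricted to the box.

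Since $\sum_lD_l2^l\leqslant\mu$, every $X_j$ belongs to $\mathcal A_{m+\mu}\cap\mathcal A^{(\mu)}$. On this space $\delta_l$ has norm at most
$$\lambda_l:=\varepsilon(m+\mu)64^{-l}\leqslant2\mu\,64^{-l}.$$
Set $\Lambda_i:=e\sum_{l>i}\lambda_l$ and $\eta_l:=\lambda_le^{\Lambda_{l-1}-D_l}$. With $x_l:=\mu4^{-l}$ we have $\Lambda_{l-1}\leqslant x_l/2$ and $D_l\geqslant x_l-1$. Hence
$$\eta:=\sum_l\eta_l\leqslant e\,\varepsilon(m+\mu)\mu^{-3}\sum_lx_l^3e^{-x_l/2}\leqslant C\varepsilon m\mu^{-2}\leqslant C.\tag{3.1}$$

We now sum over the scales one at a time. For $0\leqslant i\leqslant I$ and $k=(k_{i+1},\dots,k_I)$, let $Y^i_k$ be the sum of the $X_j$ with $(j_{i+1},\dots,j_I)=k$. For $l\leqslant i$, let $F^{i,l}_k$ be the part of this sum with $j_l=D_l$. Then
$$\dot Y^i_k=\sum_{l\leqslant i}\delta_lY^i_k+\sum_{l>i}\delta_lY^i_{k-e_l}-\sum_{l\leqslant i}\delta_lF^{i,l}_k.\tag{3.2}$$
Define $N_i(t):=\sum_ke^{|k|}\|Y_k^i(t)\|$, where $|k|$ is the sum of the entries of $k$. The operator $F^{i,l}_k$ is the sum of $Y^{l-1}_{(D_l,j_{l+1},\dots,j_i,k)}$ over $j_{l+1},\dots,j_i$, so that
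$$\sum_ke^{|k|}\|F^{i,l}_k\|\leqslant e^{-D_l}N_{l-1}.\tag{3.3}$$

The first sum in (3.2) generates an evolution by isometries. Duhamel's formula and (3.3) therefore give
$$N_i(t)\leqslant1+\int_0^t\Big(\Lambda_iN_i(s)+\sum_{l\leqslant i}\lambda_le^{-D_l}N_{l-1}(s)\Big)\mathrm ds.$$
By Gronwall's inequality, the numbers $n_i:=e^{-\Lambda_i}\sup_{t\leqslant1}N_i(t)$ satisfy $n_i\leqslant1+\sum_{l\leqslant i}\eta_ln_{l-1}$. By induction, $n_i\leqslant\prod_{l\leqslant i}(1+\eta_l)\leqslant e^\eta$.

For $i=I$ there is a single operator $Y^I\in\mathcal A^{(\mu)}$. By (3.2) it solves the equation of $X$, with the same initial value, up to the source $-\sum_l\delta_lF^{I,l}$. Thus
$$\|X(1)-Y^I(1)\|\leqslant\sum_l\eta_ln_{l-1}\leqslant\eta e^\eta,$$
and (3.1) completes the proof. □

**Proof of Theorem 3.2.** We first show that, if $\varepsilon_0$ is small enough,
$$\ell(\Phi(A))\leqslant\tfrac14\ell(A),\qquad A\in\mathcal S.\tag{3.4}$$
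Since $\Phi(1)=1$, it suffices to prove $\ell(\Phi(A))\leqslant m/4$ for $A\in\mathcal S_m$ with $m\geqslant1$ and $\|A\|=1$.

Choose a decomposition of $G-G_0$ for which the sum defining $b_6$ is at most $2\varepsilon_0$. Take self-adjoint parts and group the degrees dyadically. This gives $G-G_0=\sum_{l\geqslant1}R_l$ with $R_l=R_l^*\in\mathcal A_{2^l}$ and $b(R_l)\leqslant\varepsilon64^{-l}$, where $\varepsilon:=128\varepsilon_0$. As $G_0$ is quadratic, the operators
$$R_l(t):=e^{\mathrm i(1-t)G_0}R_l\,e^{-\mathrm i(1-t)G_0}$$
satisfy the assumptions of Lemma 3.3. The corresponding equation is solved by
$$X(t):=e^{\mathrm i(1-t)G_0}e^{\mathrm itG}A\,e^{-\mathrm itG}e^{-\mathrm i(1-t)G_0},$$
and $\Phi(A)=E(X(1))$. Since $e^{\mathrm iG_0}a_je^{-\mathrm iG_0}=-\mathrm id_j$, we have $X(0)\in\mathcal A_m\cap\mathcal A^{(0)}$. Moreover
$$\|X(1)-X(0)\|\leqslant\int_0^1\|[R(t),X(0)]\|\,\mathrm dt\leqslant u:=\varepsilon m.$$

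The contraction $E$ maps $\mathcal A^{(\mu)}$ into $\mathcal S_\mu$, because it sends even bath monomials to scalars and odd ones to zero. With $\mu_0:=\max(1,u)$ we obtain
$$\operatorname{dist}(\Phi(A),\mathbb C)\leqslant\min(1,u),\qquad\operatorname{dist}(\Phi(A),\mathcal S_\mu)\leqslant Cu\mu^{-2}\quad(\mu\geqslant\mu_0).$$
Write $\Phi(A)$ as the telescoping sum of its best approximations in $\mathbb C,\mathcal S_{\mu_0},\mathcal S_{2\mu_0},\mathcal S_{4\mu_0},\dots$. This yields
$$\ell(\Phi(A))\leqslant2\mu_0\min(1,u)+\sum_{j\geqslant1}2^j\mu_0\,\frac{2Cu}{(2^{j-1}\mu_0)^2}\leqslant(2+8C)\,\varepsilon m,$$
which proves (3.4) for small $\varepsilon_0$.

By (2.1) and (3.4), $\operatorname{dist}(\Phi^k(A),\mathbb C)\leqslant2\nu4^{-k}\|A\|$ for every $A\in\mathcal S$. Since $G(\Psi\otimes\Omega)=0$, we also have $\langle\Psi,\Phi^k(A)\Psi\rangle=\langle\Psi,A\Psi\rangle$. These two facts give i.

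To prove ii, let $T:=E(e^{\mathrm iG})$. The bath parity anticommutes with $G$ and fixes $\Omega$, so $T=E(\cos G)$ is self-adjoint. Furthermore $T\Psi=\Psi$ and $\Phi(A)\Psi=TA\Psi$. For a unit vector $X\perp\Psi$, apply i to $A=|X\rangle\langle\Psi|$. We get $\|T^kX\|\leqslant4\nu4^{-k}$ for all $k$, so $T$ has norm at most $1/4$ on $\Psi^\perp$. Using $\cos x\geqslant1-x^2/2$,
$$\frac14\geqslant\langle X,TX\rangle\geqslant1-\frac12\|G(X\otimes\Omega)\|^2=1-\frac{\pi^2}8\sum_j\|L_jX\|^2.$$
Hence $\sum_j\|L_jX\|^2\geqslant6/\pi^2>1/2$, and ii follows because $L_j\Psi=0$. □

# 4 Gibbs states

From now on $H=H_0+V$ acts on $n$ modes with generators $\gamma_1,\dots,\gamma_{2n}$. As before, $H_0$ is quadratic and $V$ is a $(q,J)$-interaction. We realize $\rho^{1/2}$ as the null vector of a family to which Theorem 3.2 applies.

## 4.1 The doubled system

Let $\mathcal H$ be the space of $2^n\times2^n$ matrices with the Hilbert–Schmidt norm $\|\cdot\|_2$. The unit vector $\Psi:=\rho^{1/2}$ is the *purified Gibbs state*, or thermofield double. Let $\Gamma$ be the parity operator of the $n$ modes. Following [Pro08], define operators on $\mathcal H$ by
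$$\Pi X:=\Gamma X\Gamma,\qquad\gamma^{\mathrm L}_jX:=\gamma_jX,\qquad\gamma_j^{\mathrm R}X:=\mathrm i\,(\Pi X)\gamma_j.$$
The $\gamma_j^{\mathrm L},\gamma_j^{\mathrm R}$ are $4n$ mutually anticommuting self-adjoint unitaries. They anticommute with $\Pi$ and generate $B(\mathcal H)$.

Let $H^{\mathrm L}$ and $H^{\mathrm R}$ denote left and right multiplication by $H$. For even $|S|$, left and right multiplication by $\gamma_S$ equal $\pm\gamma_S^{\mathrm L}$ and $\pm\gamma_S^{\mathrm R}$. Each of $H^{\mathrm L},H^{\mathrm R}$ is therefore the sum of a quadratic Hamiltonian and a $(q,J)$-interaction.

## 4.2 Modular annihilators

Annihilators of the thermofield double which compare a left and a right multiplication were considered in [CFHL19], see also [LJL26, YTZ26]. We use the normalization which makes them canonical in the free case. Write $\operatorname{ad}_H:=[H,\cdot\,]$ and
$$f(x):=(1+e^x)^{-1/2}.$$
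This function satisfies $f(x)^2+f(-x)^2=1$ and $e^{x/2}f(x)=f(-x)$.

**Definition 4.1.** *For $j=1,\dots,2n$ set*
$$K_j:=f(\beta\operatorname{ad}_H)\gamma_j,\qquad L_jX:=2^{-1/2}\big(K_jX-(\Pi X)K_j^*\big),\quad X\in\mathcal H.$$
*Let $a_j$ be the operator obtained from $L_j$ by replacing $H$ with $H_0$.*

The $K_j$ are odd, and $K_j^*=f(-\beta\operatorname{ad}_H)\gamma_j$. Right multiplication reverses commutators, so that
$$L_j=2^{-1/2}\big(f(\beta\operatorname{ad}_{H^{\mathrm L}})\gamma_j^{\mathrm L}+\mathrm if(\beta\operatorname{ad}_{H^{\mathrm R}})\gamma^{\mathrm R}_j\big).\tag{4.1}$$

**Lemma 4.2.** *We have $K_j\rho^{1/2}=\rho^{1/2}K_j^*$, that is, $L_j\Psi=0$. The $a_j$ are canonical annihilators, and the $a_j,a_j^*$ have the same linear span as the $\gamma_j^{\mathrm L},\gamma_j^{\mathrm R}$.*

**Proof.** The first claim follows from $\rho^{-1/2}K_j\rho^{1/2}=e^{\beta\operatorname{ad}_H/2}K_j=f(-\beta\operatorname{ad}_H)\gamma_j$.

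For the second, write $\beta[H_0,\gamma_j]=\sum_kh_{jk}\gamma_k$, where $h$ is Hermitian and $h^{\mathsf T}=-h$. Then
$$a_j=2^{-1/2}\sum_k\big(f(h)_{jk}\gamma_k^{\mathrm L}+\mathrm if(-h)_{jk}\gamma_k^{\mathrm R}\big).$$
Consequently
$$\{a_i,a_j^*\}=\big(f(h)^2+f(-h)^2\big)_{ij}=\delta_{ij},\qquad\{a_i,a_j\}=\big(f(h)f(-h)-f(-h)f(h)\big)_{ij}=0.$$
The two spans agree because both have dimension $4n$. □

The $a_j$ are the annihilators of the Araki–Wyss representation [AW64] of the free Gibbs state. We are now in the setting of Section 3.1, with $\nu=2n$.

**Lemma 4.3.** *There is $C=C(q)$ such that $b_6(G-G_0)\leqslant C\beta J$ whenever $C\beta J\leqslant1$.*

**Proof.** Rescaling $H$, we may take $\beta=1$. The function $f'$ is analytic for $|\operatorname{Im}x|<\pi$, and is $O(e^{-|\operatorname{Re}x|/2})$ for $|\operatorname{Im}x|\leqslant2$. Shifting the contour in its Fourier transform gives $f'(x)=\int g(t)e^{\mathrm itx}\mathrm dt$ with $|g(t)|\leqslant Ce^{-2|t|}$. Thus
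$$f(x)=f(0)+\int_{\mathbb R}g(t)\,\frac{e^{\mathrm itx}-1}{\mathrm it}\,\mathrm dt.\tag{4.2}$$

For $\sharp=\mathrm L,\mathrm R$ put $Q^\sharp:=\sum_jd_j^*\gamma^\sharp_j\in\mathcal A_2$. Expressing $d_j^*$ in the bath generators, we see that $Q^\sharp$ is a combination of two $(2,1)$-interactions with coefficients of modulus $1/2$. Hence $b(Q^\sharp)\leqslant4$ by Lemma 2.4.

Let $\tau_t^\sharp$ and $\tau_t^{0,\sharp}$ be the evolutions of $\mathcal A$ generated by $H^\sharp$ and $H_0^\sharp$. They fix the $d_j$. By (4.1) and (4.2),
$$\sum_jd_j^*(L_j-a_j)=2^{-1/2}(Z^{\mathrm L}+\mathrm iZ^{\mathrm R}),\qquad Z^\sharp:=\int_{\mathbb R}g(t)\,\frac{\tau^\sharp_tQ^\sharp-\tau_t^{0,\sharp}Q^\sharp}{\mathrm it}\,\mathrm dt.$$
Corollary 2.7 gives $b_6(Z^\sharp)\leqslant CJ\int e^{-(2-CJ)|t|}\mathrm dt\leqslant2CJ$ if $CJ\leqslant1$. The adjoint obeys the same bound, and the claim follows. □

**Theorem 4.4.** *For every $q$ there is $c_q>0$ such that the following holds for all $n$, all quadratic $H_0$ and all $(q,J)$-interactions with $\beta J\leqslant c_q$.*

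*i. (Cooling). Let $\Phi_*$ be the cooling channel in the Schrödinger picture. For every state $\sigma$ on $\mathcal H$, in trace norm,*
$$\big\|\Phi_*^k(\sigma)-|\Psi\rangle\langle\Psi|\big\|_1\leqslant8n\,4^{-k}.$$

*ii. (Poincaré inequality). For every $X\in\mathcal H$,*
$$\sum_{j=1}^{2n}\|K_jX-XK_j^*\|_2^2\geqslant\|X\|_2^2-|\operatorname{Tr}(\rho^{1/2}X)|^2.\tag{4.3}$$

**Proof.** By Lemmas 4.2 and 4.3, Theorem 3.2 applies when $c_q$ is small. Its first part gives i by duality, and its second part gives (4.3) for even $X$.

If $X$ is odd, then $X\Gamma$ is odd, hence orthogonal to $\Psi$, and
$$\sqrt2\,L_j(X\Gamma)=K_jX\Gamma+X\Gamma K_j^*=(K_jX-XK_j^*)\Gamma.$$
So (4.3) holds in this case too. Both sides of (4.3) are additive over the even and odd parts of $X$, which proves the general case. □

# 5 Applications

## 5.1 Spectral gap of Gibbs samplers

Let $D:=\sum_jK_j^*K_j$ and $B:=\frac{\mathrm i}2\tanh(\beta\operatorname{ad}_H/4)D$. The construction of [DLL24], with couplings $\gamma_j$ and filter $f$, gives the Lindbladian
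$$\mathcal L(A):=\mathrm i[B,A]+\sum_jK_j^*AK_j-\tfrac12\{D,A\}.$$
Let $\gamma_j(\omega)$ be the component of $\gamma_j$ in the eigenspace of $\operatorname{ad}_H$ with eigenvalue $\omega$. The Davies generator with Glauber rates is
$$\mathcal L_{\mathrm D}(A):=\sum_{j,\omega}\frac1{1+e^{\beta\omega}}\Big(\gamma_j(\omega)^*A\gamma_j(\omega)-\tfrac12\{\gamma_j(\omega)^*\gamma_j(\omega),A\}\Big).$$
We use the KMS inner product $\langle A,A'\rangle_\rho:=\operatorname{Tr}(\rho^{1/2}A^*\rho^{1/2}A')$.

**Theorem 5.1.** *Let $\beta J\leqslant c_q$ and let $\mathcal G$ be $\mathcal L$ or $\mathcal L_{\mathrm D}$. Then $\mathcal G$ is KMS-symmetric and has spectral gap at least $1/2$, that is,*
$$-\langle A,\mathcal GA\rangle_\rho\geqslant\tfrac12\big(\langle A,A\rangle_\rho-|\operatorname{Tr}\rho A|^2\big)$$
*for all $A$. Moreover, every state $\sigma$ satisfies $\|e^{t\mathcal G_*}\sigma-\rho\|_1\leqslant\epsilon$ once*
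$$t\geqslant n\log2+2\beta\|H\|+2\log(1/\epsilon).$$

**Proof.** Put $X:=\rho^{1/4}A\rho^{1/4}$, and let $\mathcal E(X)$ be the left-hand side of (4.3). By Lemma A.1, $\mathcal L$ is KMS-symmetric and
$$-\langle A,\mathcal LA\rangle_\rho=\frac12\int w(t)\,\mathcal E(\tau_tX)\,\mathrm dt,\tag{5.1}$$
where $w$ is a probability density. The right-hand side of (4.3) is invariant under $\tau_t$ and equals $\langle A,A\rangle_\rho-|\operatorname{Tr}\rho A|^2$. This proves the gap of $\mathcal L$.

Decomposing in eigenspaces of $\operatorname{ad}_H$, and using $\tanh0=0$, we find
$$\mathcal L_{\mathrm D}=\lim_{s\to\infty}\frac1s\int_0^s\tau_t\,\mathcal L\,\tau_{-t}\,\mathrm dt.$$
The maps $\tau_t$ are unitary for the KMS inner product and fix the identity. Hence $\mathcal L_{\mathrm D}$ inherits the symmetry and the gap.

Finally, by the Cauchy–Schwarz and Hölder inequalities,
$$|\operatorname{Tr}(\sigma e^{t\mathcal G}A)-\operatorname{Tr}\rho A|\leqslant\|\rho^{-1/4}\sigma\rho^{-1/4}\|_2\,e^{-t/2}\|X\|_2\leqslant\|\rho^{-1}\|^{1/2}e^{-t/2}\|A\|,$$
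and $\|\rho^{-1}\|\leqslant2^ne^{2\beta\|H\|}$. □

**Remark 5.2.** The same gap holds for the Davies generator with Metropolis rates $\min(1,e^{-\beta\omega})$. Its difference from $\mathcal L_{\mathrm D}$ is again a Davies generator with non-negative rates satisfying detailed balance, and is therefore non-positive.

## 5.2 Preparation of the purified Gibbs state

We identify $\mathcal H$ with two registers of $n$ qubits. Then $H^{\mathrm L}=H\otimes1$ and $H^{\mathrm R}=1\otimes H^{\mathsf T}$, and the generators $\gamma_j^{\mathrm L},\gamma_j^{\mathrm R}$ and those of the bath are Pauli strings.

We use the following standard result [GSLW19]. Suppose that a self-adjoint operator is given as $\sum_ic_iU_i$, with unitary $U_i$ and $\sum_i|c_i|\leqslant\alpha$. Then its evolution for unit time can be implemented to error $\eta$ with $O(\alpha+\log(1/\eta))$ uses of the controlled $U_i$, of a circuit loading the coefficients, and of their inverses.

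**Theorem 5.3.** *Let $\beta J\leqslant c_q$, $0<\epsilon<1/2$ and $M:=2+\beta\|H\|$. Then $\Psi$, and hence $\rho$, can be prepared to error $\epsilon$ in trace norm by $O(\log(n/\epsilon))$ cooling steps. These use controlled evolutions under $H$ and $H^{\mathsf T}$ for a total time*
$$O\big(\beta n\operatorname{polylog}(nM/\epsilon)\big),$$
*and $\operatorname{poly}(n,M,1/\epsilon)$ further gates.*

**Proof.** Take $\beta=1$. By Theorem 4.4 it suffices to apply $e^{-\mathrm iG}$ and reset the bath $k=O(\log(n/\epsilon))$ times.

Insert (4.2) in (4.1) and restrict the integral to $\eta/M\leqslant|t|\leqslant\log(1/\eta)$. This changes $L_j$ by $O(\eta)$, because $g$ decays exponentially and $\|\tau_t\gamma_j-\gamma_j\|\leqslant2M|t|$. The function $g$ has bounded derivative, so a Riemann sum with $\operatorname{poly}(M/\eta)$ nodes causes a further error $O(\eta)$.

It follows that $G$ is within $O(n\eta)$ of a self-adjoint linear combination of unitaries of the form $\theta\,e^{\mathrm itH^\sharp}\gamma_j^\sharp e^{-\mathrm itH^\sharp}$. Here $\theta$ is a bath generator and $|t|\leqslant\log(1/\eta)$, and the coefficients have total weight $\alpha=O(n\log(M/\eta))$. Apply the result quoted above, with $\eta$ a small multiple of $\epsilon/(nk)$. □

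## 5.3 The Hubbard model and the order of the threshold

**Corollary 5.4.** *On any finite set of sites, with annihilators $c_{x\sigma}$ and $n_{x\sigma}:=c_{x\sigma}^*c_{x\sigma}$, let*
$$H=\sum_{x,y,\sigma,\sigma'}t_{x\sigma,y\sigma'}\,c^*_{x\sigma}c_{y\sigma'}+\sum_xU_x\,n_{x\uparrow}n_{x\downarrow},$$
*where $t$ is any Hermitian matrix and the $U_x$ are real. If $\beta\max_x|U_x|\leqslant4c_4$, then the conclusions of Theorems 4.4, 5.1 and 5.3 hold.*

**Proof.** Up to a quadratic Hamiltonian, $U_xn_{x\uparrow}n_{x\downarrow}$ equals $U_x(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)=\pm\frac14U_x\gamma_{S_x}$, where $S_x$ consists of the four generators at $x$. These sets are disjoint, so we may take $q=4$ and $J=\frac14\max_x|U_x|$. □

The matrix $t$ may contain a chemical potential, disorder, magnetic fields and long-range hopping. For the nearest-neighbour model in fixed dimension, Corollary 5.4 and [BMT26] together give efficient preparation at all temperatures above a constant times $\min(t_{\max},|U|)$, where $t_{\max}$ is the largest hopping amplitude.

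Some bound on $\beta J$ is necessary in Theorem 5.1, as the usual Curie–Weiss bottleneck shows.

**Proposition 5.5.** *Let $\beta J\geqslant2$ and let $n$ be odd. There is a $(4,J)$-interaction such that, with $H_0=0$, the gaps of $\mathcal L$ and $\mathcal L_{\mathrm D}$ are at most $4en(2/e)^n$.*

**Proof.** Let $s_i:=\gamma_{\{2i-1,2i\}}$, $\Sigma:=\sum_is_i$ and $V:=-\frac Jn\sum_{i<j}s_is_j$. Comparison with the configuration $s_i\equiv1$ shows that the event $|\Sigma|=1$ has Gibbs probability
$$p\leqslant2^ne^{-\beta J(n^2-1)/(2n)}\leqslant e(2/e)^n.$$

The observable $A:=\operatorname{sgn}\Sigma$ commutes with $H$, is centred, and has KMS norm one. For $X=A\rho^{1/2}$, Lemma 4.2 gives $K_jX-XK_j^*=[K_j,A]\rho^{1/2}$. The operator $K_j$ flips one spin, with an amplitude of modulus at most one. Hence $\|[K_j,A]\rho^{1/2}\|_2^2\leqslant4p$. By (5.1), which holds for every $\beta$, both Dirichlet forms are at most $4np$ at $A$. □

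# Appendix A The Dirichlet form

Representations of KMS Dirichlet forms as time averages of squared commutators are known, see [RFA24, LJL26]. We derive the one used above. No smallness assumption is needed.

**Lemma A.1.** *The generator $\mathcal L$ is KMS-symmetric, and (5.1) holds with $w(t):=2/(\beta\cosh(2\pi t/\beta))$.*

**Proof.** Take $\beta=1$, so that $\int w(t)e^{\mathrm it\omega}\mathrm dt=1/\cosh(\omega/4)$. By Lemma 4.2, $Y_j:=\rho^{-1/4}K_j\rho^{1/4}$ is self-adjoint. Put $\tilde D:=\cosh(\operatorname{ad}_H/4)^{-1}D$. The identity $e^{\mp x}(1\pm\tanh x)=1/\cosh x$ gives
$$\rho^{1/4}\big(\mathrm iB-\tfrac12D\big)\rho^{-1/4}=\rho^{-1/4}\big(-\mathrm iB-\tfrac12D\big)\rho^{1/4}=-\tfrac12\tilde D.$$
Thus, with $X=\rho^{1/4}A\rho^{1/4}$,
$$-\rho^{1/4}\mathcal L(A)\rho^{1/4}=\tfrac12\{\tilde D,X\}-\sum_jY_jXY_j.\tag{A.1}$$

On the other hand, $\frac12\mathcal E$ is the quadratic form of the self-adjoint operator
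$$PX:=\tfrac12\{D,X\}-\tfrac12\sum_j\big(K_jXK_j+K_j^*XK_j^*\big).$$
In terms of the components of $Y_j$ in the eigenspaces of $\operatorname{ad}_H$, we have $K_j=\sum_\omega e^{-\omega/4}Y_j(\omega)$ and $K_j^*=\sum_\omega e^{\omega/4}Y_j(\omega)$. Hence
$$\tfrac12\big(K_jXK_j+K_j^*XK_j^*\big)=\sum_{\omega,\omega'}\cosh\Big(\frac{\omega+\omega'}4\Big)\,Y_j(\omega)\,X\,Y_j(\omega').$$
Passing from $P$ to $\int w(t)\,\tau_{-t}P\tau_t\,\mathrm dt$ cancels the hyperbolic cosine and replaces $D$ by $\tilde D$. The result is the right-hand side of (A.1), which proves both claims. □
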